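\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Copies of finite sets with prescribed size]{Copies of finite sets with prescribed size in sets of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a measurable plane set of positive upper Banach density contains a similar copy of any given finite set at some scale in every interval $[r,r+C/r]$. This rate is optimal, and it holds for every finite set in sufficiently high dimensions. We also prove that a set of positive density in $\R^d$ ($d\ge2$) contains affine copies of every finite set with every non-zero determinant. A lattice version implies that, in any finite colouring of the plane, one colour class contains parallelograms of all areas, which answers a question of Erd\H{o}s and Graham.
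\end{abstract}

\maketitle

\section{Introduction}

By a \emph{pattern} we mean a set $P=\{p_1,\dots,p_n\}$ of $n\ge2$ points of a Euclidean space. We write $\mathcal L^d$ for Lebesgue measure, $\|\cdot\|$ for the Euclidean norm and
\[
\rho(E):=\limsup_{r\to\infty}\,\sup_{x\in\R^d}\frac{\mathcal L^d(E\cap B_r(x))}{\mathcal L^d(B_r(x))}
\]
for the \emph{upper Banach density} of a measurable set $E\subseteq\R^d$. The multidimensional Szemer\'edi theorem \cite{FK} shows that if $\rho(E)>0$ then $E$ contains homothetic copies of every pattern in $\R^d$. Our subject is the accuracy with which the size of a copy can be prescribed in advance.

When $d\geq2$, two-point patterns occur at all large scales \cite{B,FM,FKW}, and so do non-degenerate simplices with at most $d$ vertices \cite{B}. Bourgain and Graham showed that general patterns do not.

\begin{example}\label{ex}{\rm\cite{B,G94}.}
If $P$ lies on no sphere, there are real $c_j$ with $\sum c_j=0$, $\sum c_jp_j=0$ and $\sum c_j\|p_j\|^2=1$. Every congruent copy $\{y_j\}$ of $rP$ satisfies $\sum c_j\|y_j\|^2=r^2$. So the set
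\[
\big\{x:\dist(c_j\|x\|^2,\Z)<\tfrac1{4n}\text{ for all }j\big\},
\]
which has positive density, contains no such copy when $r^2\in\Z+[\frac14,\frac34]$.
\end{example}

Falconer, Kova\v c and Yavicoli \cite{FKY} studied the density $\rho_{\min}(d,n)$ above which all $n$-point patterns occur at all large scales. They proved that it is at most $1-1/(n-1)$ but tends to $1$, and Kova\v c and Santos Sep\v ci\'c \cite{KS} showed that it is at least $1-O(n^{-1}\log n)$. For arbitrary positive densities there is an approximate result, due to Furstenberg, Katznelson and Weiss \cite{FKW} for triangles and to Ziegler \cite{Z} in general: each fixed neighbourhood of $E$ contains congruent copies of all large dilates of $P$. These copies need not lie in $E$, and no rate of approximation is given.

Our first theorem finds copies in $E$ itself, and shows that gaps between their scales are never of larger order than in Example \ref{ex}. For $k\ge2$ let $m(k)$ be the least $m\geq1$ for which there is a bilinear product $\R^k\times\R^m\to\R^m$ with $\|p\cdot z\|=\|p\|\,\|z\|$. By the Hurwitz--Radon theorem $m(k)$ is always finite, with $m(2)=2$, $m(3)=m(4)=4$ and $m(5)=\dots=m(8)=8$.

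\begin{theorem}\label{sim}
Let $P\subseteq\R^k$ be a pattern, let $d\ge m(k)$, and let $E\subseteq\R^d$ be measurable with $\rho(E)>0$. There is $C=C(E,P)$ such that, for every $r>0$, the set $E$ contains a congruent copy of $r'P$ for some $r'$ with
\[
r^2\le r'^2\le r^2+C .
\]
In particular this holds for every plane pattern in every dimension $d\ge2$.
\end{theorem}

Thus $r'=r+O(1/r)$, which is best possible for every non-spherical pattern by Example \ref{ex}. It also follows that the $O(1/r)$-neighbourhood of $E$ contains a congruent copy of $rP$.

Our second theorem shows that the size can be prescribed exactly if a shear is allowed as well as a rotation. Here a \emph{shear} is a map $y\mapsto y+\langle w,y\rangle v$ with $v\perp w$. For volume-preserving copies the critical density is therefore $0$, whatever the number of points, and there are no exceptional scales.

\begin{theorem}\label{aff}
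Let $d\ge2$, let $P\subseteq\R^d$ be a pattern and let $\delta>0$. If $M$ is large enough, every measurable $E\subseteq[0,M)^d$ with $\mathcal L^d(E)\ge\delta M^d$ contains a set $x+A(P)$, where $A$ is a shear followed by a rotation. When $d$ is even, $A$ may also be taken symplectic.

Consequently, if $\rho(E)>0$, then for every real $V\ne0$ the set $E$ contains a set $x+T(P)$ with $T$ linear and $\det T=V$.
\end{theorem}

Questions about prescribed volumes go back to Graham \cite{G80}, who showed that in any finite colouring of the plane one colour class contains triangles of every area. Erd\H os and Graham \cite{EG} asked about rectangles and parallelograms. Kova\v c \cite{K} gave a negative answer for rectangles. He left parallelograms open, but showed that those of unit area with a side in one of finitely many given directions can be avoided. Bj\"orklund and Fish \cite{BF} proved a density theorem for volumes of simplices in $\Z^d$. We obtain such results for all lattice patterns.

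\begin{theorem}\label{lat}
Let $d\ge2$, let $P\subseteq\Z^d$ be a pattern and let $\delta>0$. There is $q_0\in\N$ with the following property. For every $K$ and every $E\subseteq\{0,\dots,K-1\}^d$ with at least $\delta K^d$ points there is a positive integer $q\le q_0$ such that, for each integer $v$ with $0<|v|\le K/q_0$, the set $E$ contains $x+qT(P)$ for some $x$ and some integer matrix $T$ with $\det T=v$.
\end{theorem}

\begin{corollary}\label{col}
In any finite colouring of $\R^d$, $d\ge2$, there is a colour class which contains, for every pattern $P\subseteq\Q^d$ and every real $V\ne0$, a set $x+T(P)$ with $\det T=V$. In particular, in the plane this class contains the vertices of a parallelogram of every area.
\end{corollary}

The colouring here need not be measurable. In contrast with Theorem \ref{aff}, some arithmetic condition on $P$ is then necessary.

\begin{theorem}\label{neg}
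Let $P\subseteq\R^2$ consist of seven points whose coordinates are algebraically independent. There is a finite colouring of the plane with no monochromatic set $x+T(P)$ such that $|\det T|=1$.
\end{theorem}

The positive results all come from one statement, Proposition \ref{key}: suitable line segments in a space of linear maps contain a map placing a translate of $P$ in $E$, wherever the segments start. The use of lines in generic directions is taken from \cite{FKW,Z}, and also appears in \cite{BF}. We implement it with the inverse theorem of Green, Tao and Ziegler \cite{GTZ} and variants of the regularity and factorisation methods of Green and Tao \cite{GT10,GT12}. There are two new points. We never pass to a neighbourhood of $E$, and we show that matrices of rank one, along which the determinant can be held constant, are generic enough.

We do not determine the order of $1-\rho_{\min}(d,n)$, and we leave the following open.

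\begin{question}
Does Theorem \ref{sim} hold when $k\le d<m(k)$, for instance when $k=d=3$?
\end{question}

Section \ref{s2} deduces the positive results from Proposition \ref{key}, which is proved in Section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{neg}.

\section{Proofs of Theorems \ref{sim}, \ref{aff} and \ref{lat}}\label{s2}

We treat three settings together. Each involves a subgroup $X=X_\nu$ of $\R^d$, where $\nu\in\N$, and a vector space $\mathcal V$ of linear maps into $\R^d$. Each also has a family of \emph{multipliers} $a$, parametrised by integer vectors, which determine a matrix $a_0$ and a linear map $u\mapsto V_a(u)$ from $\R^d$ to $\mathcal V$.
\begin{itemize}
\item[(S)] Here $P\subseteq\R^k$, $d=m(k)$ and $X=\R^d$. The space $\mathcal V$ consists of the maps $T_z\colon p\mapsto p\cdot z$ with $z\in\R^d$. A multiplier is an integer $d\times d$ matrix $a_0$, and $V_a(u)=T_u$.
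\item[(A)] Here $P\subseteq\R^d$, $X=\R^d$, and $\mathcal V$ consists of all $d\times d$ matrices. A multiplier is a pair $(a_0,w)\in\Z\times\Z^d$, with $a_0$ regarded as a scalar matrix, and $V_a(u)=uw^{\mathsf T}$.
\item[(Z)] This is the same as (A), except that $P\subseteq\Z^d$ and $X=N_\nu^{-1}\Z^d$ for some positive integers $N_\nu$.
\end{itemize}
Define matrices $a_1,\dots,a_n$ by
\begin{equation}\label{aj}
a_ju=a_0u+V_a(u)p_j .
\end{equation}
They map $X$ into $X$, and every integer combination of the differences $a_i-a_j$ is zero or invertible. We call $a$ \emph{separating} if $a_1,\dots,a_n$ are distinct. In (A) and (Z) this forces $w\ne0$.

For positive integers $q\le L$ put $U=U(q,L):=qX\cap(0,L]^d$; note that $qX=X$ in (S) and (A). An \emph{offset} is a sequence of Borel maps $T_\nu\colon U\to\mathcal V$, bounded uniformly in $\nu$ and $u$. In setting (Z) we also require the columns of $T_\nu(u)$ to lie in $qX$. We write $[S]=\{1,\dots,S\}$.

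\begin{proposition}\label{key}
Let $M_\nu\to\infty$, with $M_\nu N_\nu\in\N$ in setting {\rm(Z)}. Let $E_\nu$ be a measurable subset of $B=B_\nu:=X\cap[0,M_\nu)^d$ of relative Haar measure at least $\delta>0$. Then there are $q,S,L\in\N$ and a separating multiplier $a$ such that, for every offset $T$ on $U(q,L)$, there are infinitely many $\nu$ for which
\[
x+\big(T_\nu(u)+sV_a(u)\big)(P)\subseteq E_\nu
\]
for some $x\in X$, $u\in U(q,L)$ and $s\in[S]$.
\end{proposition}

We postpone the proof to the next section. Each application consists of choosing an offset.

\begin{proof}[Proof of Theorem \ref{sim}]
By Fubini's theorem there are $m(k)$-dimensional cubes, with sides tending to infinity, on which $E$ is measurable and has relative measure at least $\rho(E)/2$. Apply Proposition \ref{key} to these in setting (S). Let $e(u)$ be a Borel choice of a unit vector orthogonal to $u$. Given $r$, use the offset $u\mapsto T_{re(u)}$. The map $T_{re(u)+su}$ multiplies all distances by $r'$, where
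\[
r'^2=r^2+s^2\|u\|^2\le r^2+m(k)S^2L^2 .
\]
The numbers $S$ and $L$ do not depend on $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aff}]
Suppose that there are counterexamples $E_\nu\subseteq[0,M_\nu)^d$ with $M_\nu\to\infty$, and apply Proposition \ref{key} in setting (A). Fix a unit vector $e\perp w$. As offset take a Borel choice of rotations $Q(u)$ with $Q(u)e=u/\|u\|$. Then
\[
Q(u)+suw^{\mathsf T}=Q(u)\big(I+s\|u\|\,ew^{\mathsf T}\big)
\]
is a shear followed by a rotation, a contradiction. If $d$ is even, let $J$ be the standard complex structure, and take $e=Jw/\|w\|$ and $Q(u)$ unitary. Both factors are then symplectic. For the last assertion, apply the first to an image of $P$ under a linear map of determinant $V$.
\end{proof}

In the lattice case the offsets come from the next lemma.

\begin{lemma}\label{mat}
Let $d\ge2$, let $u,w\in\Z^d\setminus\{0\}$ and let $v\in\Z$. There is an integer matrix $T$ with $\|T\|\le C_w(\|u\|+|v|)$ and $\det(T+suw^{\mathsf T})=v$ for all $s$.
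\end{lemma}

\begin{proof}
Let $b_1$ be a primitive vector parallel to $u$. Given $b_1,\dots,b_i$, choose a standard basis vector $e$ outside their span. Extend $b_1,\dots,b_i$ to a basis of $\Z^d\cap\operatorname{span}(b_1,\dots,b_i,e)$ by a vector
\[
b_{i+1}=\theta e+\theta_1b_1+\dots+\theta_ib_i
\]
with all coefficients in $[-1,1]$. This produces a basis of $\Z^d$ whose vectors have length $O_d(\|u\|)$.

Subtracting an integer combination of $b_1,\dots,b_{d-1}$ from $\pm vb_d$ gives a vector $b'$ of length $O_d(\|u\|+|v|)$ such that the matrix $T_1$ with columns $b_1,\dots,b_{d-1},b'$ has determinant $v$. Choose $T_2\in SL(d,\Z)$ with last row parallel to $w$, and put $T=T_1T_2$. Then $(T+suw^{\mathsf T})T_2^{-1}$ is obtained from $T_1$ by adding a multiple of the first column to the last.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lat}]
If the theorem fails, then for each $\nu$ there is a set $E'_\nu\subseteq\{0,\dots,K_\nu-1\}^d$ of density at least $\delta$ such that, for each $q\le\nu$, the conclusion fails for some integer $v_{\nu,q}$ with $0<|v_{\nu,q}|\le K_\nu/\nu$. Put $N_\nu=\lfloor K_\nu/\nu\rfloor$ and $M_\nu=K_\nu/N_\nu\ge\nu$, and apply Proposition \ref{key} in setting (Z) to $E_\nu=N_\nu^{-1}E'_\nu$.

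For $\nu\ge q$ and $u\in U$, let $T^*$ be the matrix given by Lemma \ref{mat} for $u^*=N_\nu u/q$, $w$ and $v_{\nu,q}$. Set $T_\nu(u)=qN_\nu^{-1}T^*$. This is bounded because $|v_{\nu,q}|\le N_\nu$, so it defines an offset. Hence, for some $\nu\ge q$, the set $E'_\nu$ contains a translate of $q(T^*+su^*w^{\mathsf T})(P)$. This contradicts the choice of $v_{\nu,q}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{col}]
Suppose that there are $t$ colours. Abelian groups are amenable, so there is a translation-invariant finitely additive probability measure on all subsets of $\R^d$. Some colour class $E$ has measure at least $1/t$. By averaging, every finite set has a translate with at least a proportion $1/t$ of its points in $E$.

After rescaling $P$ and $V$ we may assume that $P\subseteq\Z^d$. Take $q_0$ from Theorem \ref{lat} with $\delta=1/t$. Put $Q=(q_0!)^d$ and $K=q_0Q$, and choose a real matrix $A$ with $\det A=V/Q$. Apply the theorem to a suitable translate of $A(\{0,\dots,K-1\}^d)$, with $v=Q/q^d$. We obtain $x+qAT(P)\subseteq E$, where $\det(qAT)=V$.
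\end{proof}

\section{Proof of Proposition \ref{key}}\label{s3}

Fix a non-principal ultrafilter on $\N$. Limits in $\nu$, the notation $o(1)$ and the phrase `for most $\nu$' all refer to it. We usually suppress $\nu$, and call an object \emph{fixed} if it does not depend on $\nu$.

We identify $B$ with the compact group $X/M_\nu\Z^d$ and write $\E_x$ for the average over it. A \emph{function on $B$} is a uniformly bounded sequence of real measurable functions on the $B_\nu$. We put $\langle f,g\rangle=\lim_\nu\E_xfg$ and $\|f\|_2=\langle f,f\rangle^{1/2}$. Given $q,a,S,L$ and an offset $T$, define
\[
\Lambda_T(f_1,\dots,f_n):=\lim_\nu\,\E_{u\in U}\,\E_{s\in[S]}\,\E_x\prod_{j=1}^nf_j\big(x+T(u)p_j+sa_ju\big),
\]
and $\Lambda_T(f):=\Lambda_T(f,\dots,f)$. Only a proportion $o(1)$ of these configurations wrap around $B$. So by \eqref{aj} the conclusion of Proposition \ref{key} holds for $T$ whenever $\Lambda_T(1_E)>0$.

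For the zero offset a lower bound is known. Given $\delta$ and $n$, there are $c=c(\delta,n)>0$ and $S_0$ such that
\begin{equation}\label{sz}
\Lambda_0(f)\ge c\qquad\text{whenever } 0\le f\le1,\ \langle f,1\rangle\ge\delta/2\text{ and }S\ge S_0 .
\end{equation}
This is the uniform form of the Furstenberg--Katznelson theorem \cite{FK,BHMP}, applied for each $\nu$ and $u$ to the $n$ commuting translations by $a_ju$. We will show that the parameters can be chosen so that $\Lambda_T(1_E)$ is almost as large for every $T$.

We first identify the functions that make no contribution. For $h\in X^m$ write $\Delta_hf(x)=\prod_{\omega\in\{0,1\}^m}f(x+\omega\cdot h)$, and let $Q_L=X\cap[-L,L]^d$. Call $f$ \emph{uniform} if
\begin{equation}\label{unif}
\lim_{L\to\infty}\lim_\nu\,\E_{h\in Q_L^m}\big|\E_x\Delta_hf(x)\big|^2=0\qquad\text{for every }m\ge1 .
\end{equation}

\begin{lemma}\label{null}
Let $a$ be separating, let $|f_j|\le1$ for all $j$, and suppose that one of the $f_j$ is uniform. Then
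\[
\limsup_{L\to\infty}\,\sup_T|\Lambda_T(f_1,\dots,f_n)|\le\kappa(S),
\]
where $\kappa(S)$ depends only on $n$ and $S$ and tends to $0$ as $S\to\infty$.
\end{lemma}

\begin{proof}
We use the following consequence of $m$ applications of the Cauchy--Schwarz inequality. Let $t=(t_1,\dots,t_m)$ have independent coordinates and let $t'$ be an independent copy. Let $t^\omega$ have $i$th coordinate $t_i$ or $t_i'$ according as $\omega_i$ is $0$ or $1$. If $\Phi_0,\dots,\Phi_m$ are real and bounded by $1$, and $\Phi_i$ does not depend on $t_i$ for $i\ge1$, then
\begin{equation}\label{box}
\big|\E\,\Phi_0(t)\Phi_1(t)\cdots\Phi_m(t)\big|^{2^m}\le\E\prod_{\omega\in\{0,1\}^m}\Phi_0(t^\omega).
\end{equation}

We may assume that $f=f_n$ is uniform. Let $J=\lfloor\sqrt S\rfloor$. Replace $s$ by $s+t_1+\dots+t_{n-1}$, with the $t_i$ uniform in $[J]$, at a cost of at most $2nJ/S$. Then translate $x$ by $-\sum_it_ia_iu$. For $j<n$ the $j$th factor no longer depends on $t_j$. Apply \eqref{box} and H\"older's inequality, and absorb $T(u)p_n+sa_nu$ into $x$. This gives
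\[
|\Lambda_T|\le\frac{2nJ}S+\Big(\E_{t,t'}\lim_\nu\E_{u\in U}\E_x\prod_\omega f(x+c_\omega u)\Big)^{2^{1-n}},
\quad c_\omega=\sum_it_i^\omega(a_n-a_i).
\]
The offset has now disappeared. Except with probability at most $2^n/J$, the matrices $c_0-c_\omega$ with $\omega\ne0$ are all non-zero, and hence invertible. It suffices to show that the inner limit then tends to $0$ as $L\to\infty$.

List the $c_\omega$ with $\omega\neq0$ as $c_1,\dots,c_m$, and let $0<\theta<1$. Replace $u$ by $u+u_1+\dots+u_m$, with the $u_i$ uniform in $qX\cap(0,\theta L]^d$, at a cost of $O(\theta)$. Translate $x$ by $-\sum c_iu_i$. By \eqref{box}, the $2^m$th power of the resulting average is at most
\[
\E_h\E_x\Delta_hf(x),\qquad h_i=(c_0-c_i)(u_i'-u_i).
\]
For large $L$, the law of $h$ is at most $C'$ times the uniform law on $Q_{CL}^m$, where $C$ and $C'$ are independent of $L$ and $\nu$. So this expression tends to $0$ by \eqref{unif} and the Cauchy--Schwarz inequality. Now let $\theta\to0$.
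\end{proof}

Next we describe the functions that do contribute. A \emph{nilmanifold} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a cocompact lattice. A map $g\colon\R^d\to G$ is \emph{polynomial} if $\log g$ is, and its degree is that of $\log g$. For a function $f$ supported on a cube $C$ in $X$, the Gowers norm is given by
\[
\|f\|_{U^{m+1}(C)}^{2^{m+1}}=|C|^{-m}\int_{X^m}\big|\E_{x\in C}\Delta_hf(x)\big|^2\,dh ,
\]
where $|C|$ and $dh$ refer to Haar measure on $X$.

\begin{lemma}\label{inv}
Given $d$, $m$ and $\eta>0$, there are a nilmanifold $G/\Gamma$, a compact set $\mathcal F$ of real continuous functions on it, and $\eta'>0$, with the following property. If $|f|\le1$ and $\|f\|_{U^{m+1}(C)}\ge\eta$, then $\E_{y\in C}f(y)F(g(y)\Gamma)\ge\eta'$ for some $F\in\mathcal F$ and some polynomial $g$ whose degree is bounded in terms of $d,m,\eta$.
\end{lemma}

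\begin{proof}
For intervals in $\Z$ this is the inverse theorem of \cite{GTZ}, with $g(y)=g_1^yg_0$. (Take the product of the finitely many nilmanifolds occurring there, and pass to real or imaginary parts.) The case $C=\{0,\dots,K-1\}^d$ follows by means of the map $y\mapsto\sum_i(2K)^{i-1}y_i$, which is a Freiman isomorphism on $C$ and so preserves the parallelepipeds counted by the norm.

If $X=\R^d$, rescale $C$ to $[0,K)^d$, with the integer $K$ so large that $f$ is as close as we wish in mean to its averages over unit cells. By the Gowers--Cauchy--Schwarz inequality these averages have discrete Gowers norm at least $\eta/2$, so they correlate with some $F(g(z)\Gamma)$. Fix a continuous $\phi\ge0$ of integral $1$ supported in $[0,1]^d$. Then $f$ correlates with
\begin{equation}\label{susp}
y\mapsto\sum_{z\in\Z^d}\phi(y-z)F(g(z)\Gamma).
\end{equation}

To put this in the required form, let $\mathcal P$ be the group of maps $y\mapsto\prod_\beta g_\beta^{\binom y\beta}$ on $\R^d$, where $\beta$ runs over multi-indices in order of degree and $g_\beta$ lies in the $\max(1,|\beta|)$th term of the lower central series. This is a simply connected nilpotent Lie group containing $g$. Translations act on it unipotently, and the maps sending $\Z^d$ into $\Gamma$ form a lattice $\mathcal P_\Gamma$ (see \cite[\S6]{GT12} for the algebra of such maps). Thus $\R^d\ltimes\mathcal P$, with product
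\[
(y,h)(y',h')=\big(y+y',\,h(\cdot-y')h'\big),
\]
is nilpotent and has the lattice $\Z^d\ltimes\mathcal P_\Gamma$. The continuous function $(y,h)\mapsto\sum_z\phi(y-z)F(h(z)\Gamma)$ is right-invariant under this lattice and does not depend on $g$. Its value along the polynomial map $y\mapsto(y,g)$ is \eqref{susp}.
\end{proof}

Call a function $\psi$ on $B$ \emph{structured} if there are a fixed nilmanifold $G/\Gamma$, a fixed compact set $\mathcal F\subseteq C(G/\Gamma)$ and numbers $L_\nu\to\infty$ such that the following holds. For all $x\in B$ outside a set of measure $o(1)$, there are $F\in\mathcal F$ and a polynomial $g$, of degree at most a fixed bound, with
\begin{equation}\label{loc}
\psi(x+y)=F(g(y)\Gamma)\qquad(y\in Q_{L_\nu}).
\end{equation}
The structured functions form a vector space, as one sees by taking products of nilmanifolds. This space contains the constants and is closed under truncation to $[0,1]$.

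\begin{lemma}\label{dec}
There is a function $f^*$ with $0\le f^*\le1$ such that $1_E-f^*$ is uniform, $\langle f^*,1\rangle\ge\delta$, and $f^*$ is a limit in $\|\cdot\|_2$ of structured functions with values in $[0,1]$.
\end{lemma}

\begin{proof}
Choose structured functions $\psi^{(i)}$ for which $\|1_E-\psi^{(i)}\|_2$ tends to the infimum over all structured functions. By truncation we may take their values in $[0,1]$. By the parallelogram law they form a Cauchy sequence. Its limit is $f^*_\nu=\psi_\nu^{(i(\nu))}$, where $i(\nu)\to\infty$ sufficiently slowly along the ultrafilter. Then $f=1_E-f^*$ is orthogonal to every structured function, and in particular $\langle f^*,1\rangle=\langle1_E,1\rangle\geq\delta$.

Suppose that $f$ is not uniform. By a diagonal argument there are $m$, $\eta>0$ and integers $L=L_\nu\to\infty$ with $L=o(M_\nu)$ such that $\E_{h\in Q_L^m}|\E_x\Delta_hf|^2\ge\eta$ for most $\nu$. Let $K$ be a large fixed integer, and partition all but a proportion $o(1)$ of $B$ into cubes $C$ of side $KL$. For $h\in Q_L^m$,
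\[
\E_x\Delta_hf=\E_C\,\E_{x\in C}\Delta_h(f1_C)+O(1/K)+o(1).
\]
By the Cauchy--Schwarz inequality, $\|f1_C\|_{U^{m+1}(C)}$ exceeds a fixed positive number for a fixed positive proportion of the cubes. On these cubes let $\psi$ be the function supplied by Lemma \ref{inv}, and elsewhere let $\psi=0$. Then $\psi$ is structured and $\langle f,\psi\rangle>0$, a contradiction.
\end{proof}

It remains to show that the offset hardly matters for a structured function. We begin by removing the parts of a polynomial map that are invisible on bounded sets.

Let ${}^*\R$ be the field of real sequences modulo equality for most $\nu$, and let ${}^*\Z$ consist of the integer sequences. In settings (S) and (A) put $\mathbb K=\R$ and $Z_b=\{0\}$ for $b\ge1$. In setting (Z) put $\mathbb K=\Q$ and
\[
Z_b=\{N^bz/q':z\in{}^*\Z,\ q'\in\N\}.
\]
Let $O_b$ be the set of elements of ${}^*\R$ that differ from an element of $Z_b$ by $o(1)$. This is a $\mathbb K$-linear subspace of ${}^*\R$, and we choose a $\mathbb K$-linear complement $W_b$.

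If $\Phi$ is a non-zero homogeneous polynomial of degree $b$ on $\R^d$ with coefficients in $W_b$, then for every fixed $q$
\begin{equation}\label{weyl}
\lim_{L\to\infty}\lim_\nu\,\E_{u\in U(q,L)}\,e^{2\pi i\Phi(u)}=0 .
\end{equation}
In (S) and (A), some coefficient is bounded away from $0$. So \eqref{weyl} follows from the van der Corput estimate $|\int_{[0,1]^d}e^{2\pi i\Phi}|\le C_{b,d}\lambda^{-1/b}$, where $\lambda$ is the largest modulus of a coefficient. In (Z) we use the multidimensional Weyl inequality (see \cite[\S8]{GT12}): if $|\E_{z\in[K]^d}e^{2\pi i\Psi(z)}|\ge\eta$, with $\Psi$ homogeneous of degree $b$, then there is a positive integer $q'\le C$ with $\dist(q'\alpha,\Z)\le CK^{-b}$ for all coefficients $\alpha$ of $\Psi$, where $C=C(\eta,b,d)$. Take $K=\lfloor LN/q\rfloor$ and $\Psi(z)=\Phi(qz/N)$. If \eqref{weyl} failed, one $q'$ would serve for arbitrarily large $L$, and all coefficients of $\Phi$ would lie in $O_b$.

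For a nilmanifold $G/\Gamma$ we give the Lie algebra $\mathfrak g$ the rational structure spanned by $\log\Gamma$. We take coordinates in a rational basis adapted to the lower central series $\mathfrak g=\mathfrak g_1\supseteq\mathfrak g_2\supseteq\cdots$.

\begin{lemma}\label{fac}
Let $G/\Gamma$ be fixed, let $F_\nu$ lie in a fixed compact subset of $C(G/\Gamma)$, and let $g=g_\nu$ be polynomials of bounded degree. There are a fixed $F\in C(G/\Gamma)$, a fixed $q_1\in\N$ and polynomials $g'$ of bounded degree with $g'(0)=1$ such that
\begin{itemize}
\item[(i)] for each $b\geq1$, the coefficients of degree $b$ of $\log g'$ lie in $W_b$;
\item[(ii)] $F_\nu(g(y)\Gamma)=F(g'(y)\Gamma)+o(1)$, uniformly for $y\in q_1X$ in any fixed bounded set.
\end{itemize}
\end{lemma}

\begin{proof}
Write $g(0)=g_0\gamma_0$ with $g_0$ in a fixed compact set and $\gamma_0\in\Gamma$. Replacing $g$ by $g_0^{-1}g\gamma_0^{-1}$ and $F_\nu$ by $F_\nu(g_0\,\cdot)$, we may assume that $g(0)=1$. Let $F=\lim_\nu F_\nu$.

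We construct a factorisation $g=\sigma g'\gamma$ into polynomials equal to $1$ at the origin, such that the coefficients of degree $b$ of $\log\sigma$, $\log g'$ and $\log\gamma$ are respectively $o(1)$, in $W_b$ and in $Z_b$. Start with three trivial factors, and suppose that $\log g-\log(\sigma g'\gamma)$ takes values in $\mathfrak g_i$. Split each of its coefficients into three parts of the required kinds, and add these to $\log\sigma$, $\log g'$ and $\log\gamma$. By the Baker--Campbell--Hausdorff formula the new difference takes values in $\mathfrak g_{i+1}$. The process ends after a fixed number of steps.

Now $\sigma\to1$ uniformly on bounded sets, and $\gamma=1$ in (S) and (A). In (Z), the coordinates of $\log\gamma(y)$ are polynomials in $Ny$ with no constant term and with rational coefficients of fixed denominator. Since $\log\Gamma$ contains a finite-index subgroup of the integer vectors, $\gamma(y)\in\Gamma$ for $y\in q_1X$ if $q_1$ is sufficiently divisible. This gives (ii).
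\end{proof}

Let $\mathcal A$ be the real vector space of affine maps $\ell\colon p\mapsto z+Tp$ with $z\in\R^d$ and $T\in\mathcal V$. The next lemma says that the directions available to us detect every relevant polynomial on $\mathcal A$. It uses the special form of these polynomials: the determinant, for example, vanishes on all matrices of rank one.

\begin{lemma}\label{ridge}
Let $\phi_1,\dots,\phi_n$ be real homogeneous polynomials of degree $b$ on $\R^d$. If $\sum_j\phi_j(a_ju)$ vanishes identically as a polynomial in $(a,u)$, then $\sum_j\phi_j(\ell(p_j))=0$ for all $\ell\in\mathcal A$.
\end{lemma}

\begin{proof}
We may let $a$ take real values. In setting (S), the maps $p\mapsto a_0u+T_up$ are then dense in $\mathcal A$, and the result follows.

In (A) and (Z), write $\phi_j(y)=\sum_{|\beta|=b}c_{j,\beta}y^\beta$. Here $a_j=\alpha(p_j)$ for an arbitrary affine function $\alpha\colon\R^d\to\R$. Comparing coefficients of $u^\beta$ gives $\sum_jc_{j,\beta}\alpha(p_j)^b=0$ for all $\alpha$ and $\beta$. By polarisation,
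\[
\sum_jc_{j,\beta}\,\alpha_1(p_j)\cdots\alpha_b(p_j)=0
\]
for all affine functions $\alpha_1,\dots,\alpha_b$. Taking these to be coordinates of $\ell$ gives $\sum_jc_{j,\beta}\ell(p_j)^\beta=0$. Now sum over $\beta$.
\end{proof}

We need the following form of the equidistribution theorem of Green and Tao \cite[Theorem 2.9]{GT12}. Fix a nilmanifold $H/\Gamma_H$, a continuous function $\Psi$ on it, $\e>0$ and a degree bound. Then there are $C$ and a finite set $\mathcal X$ of non-trivial continuous homomorphisms $\chi\colon H\to\R$ with $\chi(\Gamma_H)\subseteq\Z$ such that, for every $S$ and every polynomial $h\colon\R\to H$ obeying the degree bound, either
\begin{equation}\label{gt}
\Big|\E_{s\in[S]}\Psi(h(s)\Gamma_H)-\int_{H/\Gamma_H}\Psi\Big|\le\e,
\end{equation}
or there is $\chi\in\mathcal X$ for which the expansion $\chi(h(s))=\sum_i\beta_i\binom si$ has $\dist(\beta_i,\Z)\le C/S$ for all $i\ge1$.

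\begin{lemma}\label{equi}
Let $\psi(y)=F_\nu(g(y)\Gamma)$, with $F_\nu$, $g$ and $q_1$ as in Lemma \ref{fac}. There is a number $I$ with the following property. For every $\e>0$ there is a non-zero polynomial $\Pi$ such that, if $q_1$ divides $q$ and $\Pi(a)\ne0$, then
\[
\limsup_{S\to\infty}\,\limsup_{L\to\infty}\,\sup_T\,\lim_\nu\,\E_{u\in U}\Big|\E_{s\in[S]}\prod_{j=1}^n\psi\big(T(u)p_j+sa_ju\big)-I\Big|\le\e .
\]
\end{lemma}

\begin{proof}
The points at which $\psi$ is evaluated are bounded and lie in $qX$, so we may replace $\psi(y)$ by $F(g'(y)\Gamma)$. For $\ell\in\mathcal A$ put
\[
\mathbf g(\ell)=\big(g'(\ell(p_1)),\dots,g'(\ell(p_n))\big)\in G^n .
\]
Among the fixed connected rational subgroups of $G^n$ that contain $\mathbf g(\mathcal A)$ for most $\nu$, let $H$ have least dimension. Put $\Gamma_H=H\cap\Gamma^n$, let $\Psi$ be the restriction of $F\otimes\dots\otimes F$ to $H/\Gamma_H$, and let $I=\int\Psi$. Write $\ell_u(p)=a_0u+V_a(u)p$. The average over $s$ in the statement is then the one in \eqref{gt}, for
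\[
h(s)=\mathbf g\big(T(u)+s\ell_u\big).
\]
Take $C$ and $\mathcal X$ from the Green--Tao theorem.

Let $\chi\in\mathcal X$. It has the form $\lambda\circ\log$, where $\lambda$ is a rational linear functional on the Lie algebra of $H$. Extend $\lambda$ to a rational functional on $\mathfrak g^n$. By Lemma \ref{fac}(i), the homogeneous part of degree $b$ of $\chi(\mathbf g(\ell))$ has the form
\[
\Phi_b(\ell)=\sum_j\phi_{j,b}(\ell(p_j)),
\]
where each $\phi_{j,b}$ is homogeneous of degree $b$ with coefficients in $W_b$. The coefficients of $\Phi_b$ also lie in $W_b$, since the coordinates of $P$ belong to $\mathbb K$. The kernel of $\chi$ is a connected rational subgroup of smaller dimension than $H$, so $\chi\circ\mathbf g\ne0$. Let $b\ge1$ be its degree.

Choose a $\mathbb K$-linear functional $W_b\to\mathbb K$ that is non-zero on some coefficient of $\Phi_b$. Apply it to the coefficients of the $\phi_{j,b}$, and use Lemma \ref{ridge} for the resulting fixed polynomials. We obtain a fixed non-zero polynomial $\Pi_\chi$ such that, if $a$ is a multiplier with $\Pi_\chi(a)\ne0$, then
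\[
u\mapsto\Phi_b(\ell_u)=\sum_j\phi_{j,b}(a_ju)
\]
is a non-zero homogeneous polynomial with coefficients in $W_b$.

Since $b$ is the top degree, the coefficient of $\binom sb$ in $\chi(h(s))$ is $b!\,\Phi_b(\ell_u)$, \emph{whatever the offset}. By \eqref{weyl}, applied to its non-zero integer multiples, this coefficient becomes equidistributed modulo $1$ as $u$ ranges over $U$, when we take the limit in $\nu$ and then let $L\to\infty$. In this limit it lies within $C/S$ of an integer for a proportion at most $2C/S$ of the $u$.

Put $\Pi=\prod_{\chi\in\mathcal X}\Pi_\chi$. If $\Pi(a)\ne0$, then \eqref{gt} holds for all offsets outside a set of $u$ of limiting proportion at most $2C|\mathcal X|/S$. Letting $S\to\infty$ completes the proof.
\end{proof}

We can now combine these results.

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that the proposition fails. Then for every choice of $q,S,L$ and of a separating $a$ we can select an offset $T=T^{q,a,S,L}$ with $\Lambda_T(1_E)=0$. For other $a$ put $T=0$.

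Take $c$ from \eqref{sz} and let $\e=\min(\delta/2,\,c/(4n))$. Take $f^*$ from Lemma \ref{dec}, and a structured $\psi$ with $0\le\psi\le1$ and $\|f^*-\psi\|_2\le\e$. Then $\langle\psi,1\rangle\ge\delta/2$.

Let $\mu$ be the Loeb probability measure \cite{L} on the ultraproduct of the $B_\nu$. Limits in $\nu$ of uniformly bounded measurable functions are $\mu$-measurable, and their integrals are the limits of the averages. For a point $x=(x_\nu)$ of the ultraproduct define
\[
D_{q,a,S,L}(x)=\lim_\nu\E_{u\in U}\Big|\E_{s}\prod_j\psi\big(x+T(u)p_j+sa_ju\big)-\E_{s}\prod_j\psi(x+sa_ju)\Big| .
\]
For $\mu$-almost every $x$ the representation \eqref{loc} holds for most $\nu$. We may therefore apply Lemma \ref{equi} to $\psi(x+\cdot)$, once with the offset $T$ and once with the zero offset.

Let $\E_a^R$ denote the average over multipliers with all entries in $[R]$. The zeros of a non-zero polynomial form a proportion of these that tends to $0$ as $R\to\infty$. Hence, with $q$ running through the factorials,
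\[
\limsup_{q\to\infty}\,\limsup_{R\to\infty}\,\E_a^R\,\limsup_{S\to\infty}\,\limsup_{L\to\infty}D_{q,a,S,L}(x)=0
\]
for almost every $x$. Since $0\le D\le1$, repeated use of Fatou's lemma gives the same identity with $\int D_{q,a,S,L}\,d\mu$ in place of $D_{q,a,S,L}(x)$. The non-separating multipliers also lie in the zero set of a non-zero polynomial. So we may fix $q$ and a separating $a$ such that
\[
\limsup_{S\to\infty}\,\limsup_{L\to\infty}|\Lambda_T(\psi)-\Lambda_0(\psi)|\le\e .
\]

For every choice of the parameters, translation invariance gives $|\Lambda_T(f^*)-\Lambda_T(\psi)|\le n\e$. Changing one factor at a time and applying Lemma \ref{null} to the uniform function $1_E-f^*$, we get
\[
\limsup_{L\to\infty}|\Lambda_T(1_E)-\Lambda_T(f^*)|\le n\kappa(S).
\]
Finally, $\Lambda_0(\psi)\ge c$ for $S\ge S_0$, by \eqref{sz}. Taking first $S$ and then $L$ large, we conclude that
\[
\Lambda_T(1_E)\ge c-(n+2)\e\ge c/2>0,
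\]
contrary to the choice of $T$.
\end{proof}

\section{Proof of Theorem \ref{neg}}\label{s4}

The colouring follows the method of \cite{EGM}, with the squared norm replaced by a form built from a derivation. Obstructions arising from the coordinate field also govern which sets are Ramsey for congruent copies, see \cite{OAI}, and we claim no novelty for this device.

\begin{proof}[Proof of Theorem \ref{neg}]
Write $p_j=(\xi_j,\eta_j)$ for $1\le j\le7$. The polynomials of degree at most $2$ on $\R^2$ form a space of dimension $6$, so there is a non-zero real vector $(c_j)$ with $\sum c_jQ(p_j)=0$ for every such $Q$. As $\sum c_j=0$, we may assume that $c_1$ and $c_2$ are non-zero.

By algebraic independence there is a derivation $\partial\colon\R\to\R$ with
\[
\partial\eta_1=\frac1{c_1(\xi_1-\xi_2)},\qquad\partial\eta_2=\frac{-1}{c_2(\xi_1-\xi_2)},
\]
which vanishes on the other twelve coordinates. We apply it entrywise to vectors and matrices. Then
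\[
\sum_jc_j\,\partial p_j=0,\qquad\sum_jc_j\det(p_j,\partial p_j)=1 .
\]
Put $\phi(y)=\det(y,\partial y)$. If $y_j=x+Tp_j$, then
\[
\phi(y_j)=\det\big(x+Tp_j,\ \partial x+(\partial T)p_j\big)+\det(x,T\partial p_j)+\det T\cdot\det(p_j,\partial p_j).
\]
The first term is a polynomial of degree at most $2$ in $p_j$, and the second is linear in $\partial p_j$. Therefore
\[
\det T=\sum_jc_j\phi(y_j)=\sum_{j=2}^7c_j\big(\phi(y_j)-\phi(y_1)\big).
\]
Colour each $y\in\R^2$ by the residues modulo $14$ of the seven integers $\lfloor7c_j\phi(y)\rfloor$. If the $y_j$ all have the same colour, each term of the last sum is within $1/7$ of an even integer. So $\det T$ is within $6/7$ of an even integer, and $|\det T|\ne1$.
\end{proof}

\end{document}
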